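\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,yhmath}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\fdim}{fdim}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\BB}{\mathbf{B}}
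\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Dqh}{\mathrm{D}_{\mathrm{qh}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\w}[1]{\wideparen{#1}}

\begin{document}
\title{Bernstein's theorem for $\w{\D}$-modules on rigid analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We attach a dimension to complexes of $\w{\D}$-modules which need not be coadmissible, by measuring the metric entropy of their sections. The quasi-coherent complexes on $X$ of dimension at most $\dim X$ include all integrable connections. We prove that they are stable under tensor products, all extraordinary inverse images and all partially proper direct images, with no condition on exponents. Over a discretely valued field, a $\C$-complex lies in this class exactly when its cohomology is weakly holonomic, so these operations preserve weak holonomicity whenever they preserve coadmissibility. We also show that the analytic de Rham cohomology of every algebraic holonomic $\D$-module has finite-dimensional Hausdorff quotient.
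\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The theory of holonomic $\D$-modules on algebraic varieties rests on a theorem of Bernstein: the numerical condition of having minimal dimension survives tensor products, inverse images and direct images. In this paper we prove such a theorem for the sheaf $\w{\D}_X$ of Ardakov--Wadsley \cite{AW} on a smooth rigid analytic variety $X$ over a complete nonarchimedean field $K$ of mixed characteristic.

Two notions of holonomicity have been proposed in this setting. Ardakov--Bode--Wadsley \cite{ABW} define the dimension $d(\M)$ of a coadmissible module homologically, and call $\M$ \emph{weakly holonomic} if $d(\M)\leq\dim X$. They prove stability under duality and closed embeddings, but also find weakly holonomic modules with infinite-dimensional fibres. Bode \cite{BodeHol}, following Caro, makes stability part of the definition: a $\C$-complex (the derived analogue of a coadmissible module) is \emph{holonomic} if it stays a $\C$-complex under repeated smooth pullback, local cohomology and duality. He obtains stability under inverse images, duality and projective direct images, and leaves tensor products as an open problem.

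Any theory built from coadmissible modules meets the following obstruction. Bitoun--Bode \cite{BB} showed that for suitable $p$-adic Liouville numbers $\lambda$, the direct image of the connection $\O x^\lambda$ from the punctured disc to the disc is not coadmissible. So no class of $\C$-complexes containing all integrable connections is stable under direct images, even along Zariski open embeddings.

We therefore give up coadmissibility and keep the dimension. For this we need a dimension which makes sense without finite generation. Modulo $\pi^l$, the restriction map from functions on a $d$-dimensional polydisc to functions on a smaller one has an image with about $l^d$ generators. We turn this observation into a \emph{functional dimension} $\fdim$ for arbitrary complexes of bornological spaces, and for sheaves of them. A complex of $\w{\D}_X$-modules is called \emph{quasi-holonomic} if it is quasi-coherent over $\O_X$ and has functional dimension at most $\dim X$ (Definition \ref{defqh}). These complexes form a full subcategory $\Dqh(\w{\D}_X)$ of the derived category $\mathrm{D}(\w{\D}_X)$ of \cite{Bode6Op}.

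\begin{thm}[{Theorem \ref{stability}, Corollary \ref{qhstable}}]\label{introA}
The category $\Dqh(\w{\D}_X)$ is a thick subcategory containing all integrable connections. It is closed under colimits and countable limits. Quasi-holonomicity is preserved by
\begin{enumerate}[(i)]
\item the tensor product $\widetilde{\otimes}^{\mathbb{L}}_{\O_X}$,
\item $f^!$, for every morphism $f$ of smooth rigid analytic $K$-varieties,
\item $f_+$, for every partially proper morphism $f$ of such varieties,
\item local cohomology along any Zariski closed subvariety.
\end{enumerate}
\end{thm}

Here partially proper means separated and without relative boundary. This covers proper morphisms, Zariski open embeddings, all morphisms between Stein spaces and the analytifications of all algebraic morphisms. The hypothesis cannot be dropped (Lemma \ref{closeddisc}).

On coadmissible modules, the new dimension is the old one.

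\begin{thm}[{Theorem \ref{comparison}, Corollary \ref{bernstein}}]\label{introB}
Suppose that $K$ is discretely valued.
\begin{enumerate}[(i)]
\item A coadmissible $\w{\D}_X$-module $\M$ has $\fdim\M\leq n$ if and only if $d(\M)\leq n$.
\item A $\C$-complex is quasi-holonomic if and only if its cohomology is weakly holonomic, and then its dual is quasi-holonomic.
\item Suppose that a $\C$-complex is obtained from weakly holonomic modules by finitely many of the operations in Theorem \ref{introA} and by dualising $\C$-complexes. Then its cohomology is weakly holonomic.
\end{enumerate}
\end{thm}

In (iii), the intermediate complexes need not be $\C$-complexes unless they are dualised. Thus loss of coadmissibility is the only way in which these operations can fail to preserve weak holonomicity. Part (i) also shows that $d(\M)$ depends only on the underlying sheaf of Fr\'echet spaces.

Over a point, quasi-holonomicity says that Hausdorff cohomology is pro-finite-dimensional. For algebraic coefficients, the method gives true finiteness.

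\begin{thm}[{Theorem \ref{finiteness}}]\label{introC}
Let $M$ be a holonomic $\D$-module on a smooth algebraic $K$-variety $X$, for instance any algebraic integrable connection. Then the maximal Hausdorff quotient of $\mathrm{H}^i_{\mathrm{dR}}(X^{\an},\w{\D}\otimes_{\D}M)$ is finite-dimensional for every $i$.
\end{thm}

The groups themselves can be infinite-dimensional (Lemma \ref{liouville}). The finiteness and comparison theorems of \cite{Andre} and \cite{PP} exclude this by hypotheses of non-Liouville type, whereas Theorem \ref{introC} has no such hypothesis.

We should say what we do not prove. Duality is treated only on $\C$-complexes. Our category is not the category $\mathrm{D}_{\mathrm{hol}}(\w{\D}_X)$ of \cite{BodeHol}, and we make no claim about tensor products there. Being closed under colimits, $\Dqh$ is an analogue of ind-holonomic complexes, so its objects need not have finite length.

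The key step is Theorem \ref{koszul}: if $x$ and $\partial$ act on a complex with $[\partial,x]=1$, then the cone of $x$ has dimension at least one less. We adapt Bernstein's counting argument \cite{Bernstein} and the usual proof of Kashiwara's equivalence. The operators $1,\partial,\dots,\partial^{N-1}$ embed $N$ copies of $\ker x$ into the module, with a distortion which is only exponential in $N$. Working modulo $\pi^l$, this distortion is invisible as long as $N=o(l)$. No operator has to be inverted, so small divisors never appear.

Functional dimension goes back to Kolmogorov and to Gelfand--Vilenkin \cite{GV}, and K\=omura \cite{Komura} studied it for solution spaces of differential equations. What we add is a version for complexes which is compatible with cones. The dimension inequalities in Theorem \ref{stability} are analogues of Raskin's theorem on the holonomic defect of non-coherent algebraic $\D$-modules \cite{Raskin}. Hilbert polynomials over completed Weyl algebras, which enter section 5, were used by Reichardt \cite{Reichardt} to bound lengths. For quasi-coherent sheaves we follow Ben-Bassat--Kremnizer \cite{BBK} and Soor \cite{Soor1}, \cite{Soor2}.

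The paper is organised as follows.

In section 2, we define functional dimension and study tensor products and limits. In section 3, we prove the estimate for Koszul complexes.

In section 4, we introduce quasi-holonomic complexes and prove Theorem \ref{introA}. Sections 5 and 6 contain the proofs of Theorems \ref{introB} and \ref{introC}.

Section 7 collects examples and questions.

\subsection*{Conventions and notation}
We write $R$ for the valuation ring of $K$ and $k$ for its residue field, and fix $\pi\in R$ with $0<|\pi|<1$. Only in section 5 is the valuation assumed discrete. Rigid analytic varieties are smooth, separated and equidimensional, and have a countable, locally finite admissible affinoid covering.

We use the categories and functors of \cite{Bode6Op}, as summarised in \cite[section 2]{BodeHol}. We regard $\V=\mathrm{D}(\mathrm{Ind}(\mathrm{Ban}_K))$ as a stable $\infty$-category with its left t-structure. Fr\'echet spaces become objects of $\V$ through their bounded subsets. For objects of $\V$, and for sheaves or modules in $\V$, we abbreviate $\widetilde{\otimes}^{\mathbb{L}}$ to $\otimes$. The space of entire functions in $y_1,\dots,y_r$ is denoted by $K\{y_1,\dots,y_r\}$.

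\section{Functional dimension}
\subsection{Small sequences of modules}
The \textbf{width} $w(P)$ of an $R$-module $P$ is the supremum of the minimal numbers of generators of its finitely generated submodules. It does not increase on passing to subquotients. By Nakayama's lemma it is subadditive in extensions and additive in direct sums. As $R$ is a valuation ring, $w(K^a)=a$. Moreover,
\begin{equation}\label{tor}
w(\Tor_i^R(P,P'))\leq w(P)w(P')\qquad (i=0,1).
\end{equation}
To see this, reduce by filtered colimits to $P=R^a/L$ with $a\leq w(P)$. Then $P\otimes_RP'$ is a quotient of $P'^a$, and $\Tor_1$ embeds in $L\otimes_RP'$, where $L$ is a filtered union of free modules of rank at most $a$.

Let $\A$ be the abelian category of sequences $Y=(Y_l)_{l\geq1}$ of $R$-modules. A \textbf{gauge} is a sequence $g=(g_l)$ of positive real numbers.

\begin{defn}
A sequence $Y\in\A$ is \textbf{$g$-small} if for every $\delta>0$,
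\begin{equation*}
w(\pi^{\lfloor\delta l\rfloor}Y_l)=O(g_l)\qquad\text{as }l\to\infty.
\end{equation*}
It is \textbf{negligible} if for every $\delta>0$ we have $\pi^{\lfloor\delta l\rfloor}Y_l=0$ for $l\gg0$.
\end{defn}

If $0\to P'\to P\to P''\to0$ is exact, then $\pi^{2j}P$ is an extension of a quotient of $\pi^jP''$ by the submodule $\pi^j(P'\cap\pi^jP)$ of $\pi^jP'$. Hence the $g$-small sequences form a Serre subcategory $\cS_g$, which contains the Serre subcategory $\cS_0$ of negligible sequences. If $k_l=o(l)$, then multiplication by $(\pi^{k_l})_l$ is invertible in $\A/\cS_0$.

Put $\Q=\mathrm{Ind}(\A/\cS_0)$. An object or a morphism of $\Q$ is called $g$-small if it is sent to zero by the exact functor $\Q\to\mathrm{Ind}(\A/\cS_g)$. The $g$-small objects form a Serre subcategory which is closed under filtered colimits. We will use the following observation twice:
\begin{itemize}
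\item[$(*)$] if two composable morphisms between three-term exact sequences are $g$-small on the outer terms, then their composite is $g$-small on the middle term.
\end{itemize}

For a sequence $a=(a_l)$ of positive integers, set $Y^a=(Y_l^{\oplus a_l})_l$. This induces an exact endofunctor of $\Q$, and additivity of the width gives
\begin{equation}\label{power}
Y^a\text{ is $g$-small}\iff Y\text{ is $(g/a)$-small}.
\end{equation}

\subsection{Definition and first properties}
By a \textbf{Banach complex} we mean a bounded complex $A$ of spaces of the form $c_0(I)$. We always rescale the norms so that the unit balls form a subcomplex $A^\circ$. The spaces $c_0(I)$ are compact projective generators of $\mathrm{Ind}(\mathrm{Ban}_K)$. So Banach complexes are compact in $\V$, morphisms between them are homotopy classes of chain maps, and every object or cofibre sequence in $\V$ is a filtered colimit of objects or cofibre sequences of Banach complexes.

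By a theorem of Gruson \cite[Theorem 5.9]{vR}, a closed subspace of $c_0(I)$ has an orthonormal basis. Thus $\tau^{\leq m}A$ is again a Banach complex, and every Banach space is resolved by a two-term Banach complex.

For a Banach complex $A$, put
\begin{equation*}
h^i(A)=\big(\mathrm{H}^i(A^\circ/\pi^l)\big)_l\in\A/\cS_0.
\end{equation*}
Chain maps and homotopies preserve unit balls after multiplication by a power of $\pi$, and $\pi$ is invertible in $\A/\cS_0$. So $h^*$ is a cohomological functor on Banach complexes. It extends to a cohomological functor $h^*:\V\to\Q$ which commutes with filtered colimits. For a Banach space $E$, it is concentrated in degree zero, with $h^0(E)=(E^\circ/\pi^l)_l$.

\begin{defn}
An object or morphism of $\V$ is \textbf{$g$-small} if its image under $h^i$ is $g$-small for every $i$. It has \textbf{functional dimension at most $n$}, written $\fdim\leq n$, if it is $g$-small for every gauge $g$ with $g_l/l^n\to\infty$.
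\end{defn}

For a chain map $\alpha:A\to A'$ preserving unit balls, let $I_l(\alpha)$ be the image of $\mathrm{H}^*(A^\circ/\pi^l)\to\mathrm{H}^*(A'^\circ/\pi^l)$. Concretely, a morphism $C\to C'$ is $g$-small if and only if, for every Banach complex $A$ mapping to $C$, the composite factors as
\begin{equation*}
A\xrightarrow{\ \alpha\ }A'\to C',\qquad (I_l(\alpha))_l\in\cS_g,
\end{equation*}
with $A'$ a Banach complex. An object is $g$-small if and only if its identity morphism is.

\begin{lem}\label{basic}
\leavevmode
\begin{enumerate}[(i)]
\item The $g$-small objects form a thick subcategory of $\V$ which is closed under colimits. The colimit of a sequence of $g$-small morphisms is $g$-small.
\item An object $C$ is $g$-small if and only if every $\mathrm{H}^i(C)$ is $g$-small.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) is clear. For (ii), let $A$ be a Banach complex. The cocycles form a saturated submodule of $A^\circ$, so
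\begin{equation}\label{trunc}
h^j(\tau^{\leq m}A)\to h^j(A)\ \text{ is bijective for $j<m$ and injective for $j=m$.}
\end{equation}
Passing to colimits, $h^j$ vanishes on $\V^{\leq m}$ for $j>m$, and on $\V^{\geq m}$ for $j<m-1$. This gives exact sequences
\begin{equation*}
0\to h^0(\mathrm{H}^iC)\to h^i(C)\to h^{-1}(\mathrm{H}^{i+1}C)\to0.\qedhere
\end{equation*}
\end{proof}

\subsection{Tensor products and limits}
\begin{prop}\label{tensorK}
If $\fdim C\leq n$ and $\fdim C'\leq n'$, then $\fdim(C\otimes_KC')\leq n+n'$.
\end{prop}
\begin{proof}
A gauge growing faster than $l^{n+n'}$ is a product $gg'$ of gauges growing faster than $l^n$ and $l^{n'}$. Let $A_0\to C$ and $A'_0\to C'$ be maps from Banach complexes. Factor them through $g$-small maps $A_0\to A_1\to A_2$ and $g'$-small maps $A'_0\to A'_1\to A'_2$. It suffices to show that $A_0\otimes A_0'\to A_2\otimes A_2'$ is $gg'$-small.

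The complex $(A_j\otimes A'_j)^\circ/\pi^l$ is naturally a direct summand of $(A_j^\circ/\pi^l)\otimes^{\mathbb{L}}_R(A_j'^\circ/\pi^l)$. By the K\"unneth formula, the cohomology of the latter is an extension of the modules
\begin{equation*}
\Tor_i^R\big(\mathrm{H}^*(A_j^\circ/\pi^l),\mathrm{H}^*(A_j'^\circ/\pi^l)\big),\qquad i=0,1.
\end{equation*}
On these modules, each transition map factors through $\Tor_i(I_l,I'_l)$, where $(I_l)$ is $g$-small and $(I'_l)$ is $g'$-small. Multiplication by $\pi^{2s}$ on $\Tor_i(I_l,I_l')$ factors through $\Tor_i(\pi^sI_l,\pi^sI'_l)$. So these sequences are $gg'$-small by \eqref{tor}, and we conclude by $(*)$.
\end{proof}

\begin{prop}\label{limits}
\leavevmode
\begin{enumerate}[(i)]
\item A countable product of morphisms $C_i\to C'_i$ with $\fdim\leq n$ has $\fdim\leq n$. In particular, objects with $\fdim\leq n$ are closed under countable limits.
\item If the maps in a tower $C_0\leftarrow C_1\leftarrow\cdots$ have $\fdim\leq n$, then so does $\mathrm{R}\varprojlim C_i$. If the $C_i$ are Banach spaces, so does the Fr\'echet space $\varprojlim C_i$.
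\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $g/l^n\to\infty$, and choose a gauge $g'$ with $g'/l^n\to\infty$ and $g/g'\to\infty$. Let $A$ be a Banach complex in degrees $[a,b]$ with a map to $\prod_{i\geq1} C_i$. Each composite $A\to C'_i$ factors through a $g'$-small map $A\to A_i$. By \eqref{trunc}, we can replace $A_i$ by its subcomplex $\sigma^{\geq a-1}\tau^{\leq b}A_i$, so that the $A_i$ lie in a fixed range of degrees.

Let $\alpha_i:A\to A_i$ be these maps, normalised to preserve unit balls. Choose integers $m_1<m_2<\cdots$ such that
\begin{equation*}
w\big(\pi^{\lfloor l/i\rfloor}I_l(\alpha_i)\big)\leq2^{-i}g_l\qquad\text{for all }l>m_i.
\end{equation*}
Let $A'$ be the $c_0$-direct sum of the $A_i$, and let $\alpha=(\pi^{m_i}\alpha_i)_i:A\to A'$. The map $A\to\prod C'_i$ factors through $\alpha$, by means of the maps
\begin{equation*}
A'\to A_i\xrightarrow{\pi^{-m_i}}A_i\to C_i'.
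\end{equation*}
Moreover, $I_l(\alpha)$ is contained in $\bigoplus_{m_i<l}I_l(\alpha_i)$. Given $\delta>0$, the summands with $i\geq1/\delta$ contribute at most $g_l$ to the width of $\pi^{\lfloor\delta l\rfloor}I_l(\alpha)$. The finitely many others contribute $O(g'_l)$. So $\alpha$ is $g$-small.

(ii) For each $j$, the limit $L=\mathrm{R}\varprojlim C_i$ lies in a triangle $L\to\prod_{i\geq j}C_i\to\prod_{i\geq j}C_i$. The transition maps give a morphism from the $(j+1)$st triangle to the $j$th which is an isomorphism on $L$. Now use (i) and $(*)$. The last claim follows from Lemma \ref{basic}.(ii).
\end{proof}

For example, $\fdim K\{y_1,\dots,y_r\}\leq r$, since the restriction maps between polydiscs of radii $|\pi|^{-i}$ are $l^r$-small.

\subsection{Dimension zero}
We write $1$ for the constant gauge.

\begin{lem}\label{hausdorff}
Let $C$ be a complex of Fr\'echet spaces, and let $\overline{H}$ be the maximal Hausdorff quotient of its $i$th cohomology group.
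\begin{enumerate}[(i)]
\item If $\fdim C\leq0$, then $\overline{H}$ is a product of at most countably many copies of $K$.
\item If $C$ is $1$-small, then $\overline{H}$ is finite-dimensional.
\end{enumerate}
\end{lem}
\begin{proof}
For a continuous seminorm $q$ on $C^i$, let $B_q$ be the separated completion of $C^i/dC^{i-1}$ with respect to $q$. The maps $\overline{H}\to B_q$ define the topology of $\overline{H}$. Any sequence of cocycles can be rescaled so that it tends to zero. It then defines maps $\beta_q:c_0\to C[i]\to B_q$, which we normalise to preserve unit balls. If $\beta_q$ has rank at least $r$, then for every constant $c$,
\begin{equation}\label{rank}
w\big(\pi^{\lfloor l/2\rfloor+c}I_l(\beta_q)\big)\geq r\qquad\text{for }l\gg0.
\end{equation}
Indeed, the image of the unit ball contains a free module of rank $r$, and this is commensurable with its saturation in $B_q^\circ$.

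In case (i), the widths in \eqref{rank} are $O(g)$ for every gauge $g$ tending to infinity, so they do not tend to infinity. Hence every $\beta_q$ has finite rank. As the cocycles were arbitrary, $\overline{H}$ has finite-dimensional image in each $B_q$, which proves (i).

In case (ii), the map $c_0\to C[i]$ factors through a $1$-small map $\alpha$ to a Banach complex. Let $r_0$ bound $w(\pi^{\lfloor l/2\rfloor}I_l(\alpha))$ for large $l$. By \eqref{rank}, every $\beta_q$ has rank at most $r_0$. So the chosen cocycles span a finite-dimensional subspace of $\overline{H}$, which proves (ii).
\end{proof}

\section{Koszul complexes}
Let $W_r$ be the Weyl algebra over $K$ with generators $x_1,\dots,x_r,\partial_1,\dots,\partial_r$. Let $\w{W}_r$ be the Fr\'echet algebra of series $\sum c_{\alpha\beta}x^\alpha\partial^\beta$ which are entire in all $2r$ variables. Any homomorphism from $W_r$ to a limit of Banach algebras extends continuously to $\w{W}_r$.

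Fix a sequence $N=(N_l)$ of positive integers with $N_l=o(l)$. An \textbf{$N$-matrix} of size $b\times a$ is a sequence $P=(P_l)$ of $b_l\times a_l$ matrices over $W_r$ with the following property: for some constant $c$, all entries of $P_l$ have degree at most $cN_l$ and coefficients of absolute value at most $e^{cN_l}$. Sums and products of $N$-matrices are $N$-matrices.

\begin{defn}
An \textbf{$N$-action} of $W_r$ on $Y\in\Q$ assigns to each $N$-matrix $P$ of size $b\times a$ a morphism $P_Y:Y^a\to Y^b$. It is required to respect sums, products and identities, and to satisfy $(u\cdot1_a)_Y=(u_Y)^a$ for $u\in W_r$.
\end{defn}

\begin{lem}\label{action}
If $M$ is a complex of $\w{W}_r$-modules, then each $h^i(M)$ carries an $N$-action of $W_r$ in which $u\in W_r$ acts by $h^i(u)$.
\end{lem}
\begin{proof}
In $\V$, the space $\w{W}_r$ is a filtered union of weighted $c_0$-spaces. Choose $k_l=o(l)$ with $k_l/N_l\to\infty$. If $P$ is an $N$-matrix, then the entries of all the $\pi^{k_l}P_l$ form a bounded subset of $\w{W}_r$. So they lie in the unit ball of one such space $E$.

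For a Banach complex $A$, tensoring with these entries gives chain maps
\begin{equation*}
(A^\circ)^{a_l}\to((E\otimes A)^\circ)^{b_l}.
\end{equation*}
Divide the induced map by $(\pi^{k_l})_l$ in $\A/\cS_0$ and pass to colimits. We obtain a morphism $h^i(C)^a\to h^i(\w{W}_r\otimes C)^b$ which is natural in $C\in\V$, additive in $P$, and independent of $(k_l)$ and $E$. Let $P_Y$ be its composite, for $C=M$, with the map induced by the action.

Applying the construction to $P$ and then to $P'$ amounts to tensoring with the matrix product $P'\otimes P$, which has entries in $\w{W}_r\otimes\w{W}_r$. Multiplication sends this matrix to $P'P$. So associativity of the action gives $P'_YP_Y=(P'P)_Y$. The remaining conditions are immediate.
\end{proof}

\begin{prop}\label{count}
Let $Y\in\Q$ be $g$-small, with an $N$-action of $W_r$. Then the cohomology objects of the Koszul complexes $\Kos(x_1,\dots,x_r;Y)$ and $\Kos(\partial_1,\dots,\partial_r;Y)$ are $(g/N^r)$-small.
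\end{prop}
\begin{proof}
The automorphism $x_i\mapsto\partial_i$, $\partial_i\mapsto-x_i$ preserves $N$-matrices, so we need only treat the first complex. The cohomology of $\Kos(x_1,\dots,x_{r-1};Y)$ inherits an $N$-action of the algebra generated by $x_r$ and $\partial_r$. By induction, we may therefore assume $r=1$.

For $0\leq i<N_l$, put
\begin{equation*}
Q_i=\Big(\sum_{m<N_l}\frac{\partial^mx^m}{m!}\Big)\frac{(-x)^i}{i!}.
\end{equation*}
On $W_1/W_1x=K[\partial]$, the element $x$ acts as minus the derivative. By Taylor's formula, $Q_i$ sends a polynomial of degree less than $N_l$ to its $i$th coefficient. Thus $Q_i\partial^j-\delta_{ij}\in W_1x$ for $0\leq i,j<N_l$.

Let $Q$ be the column with entries $Q_i$, and let $P$ be the row $(1,\partial,\dots,\partial^{N_l-1})$. Since $|1/m!|\leq|p|^{-m}$, these are $N$-matrices, and
\begin{equation*}
QP=1_N+S\cdot(x1_N)
\end{equation*}
for some $N$-matrix $S$. Hence $P_Y$ restricts to a monomorphism $(\ker x_Y)^N\to Y$.

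Now transpose this identity and apply the anti-automorphism $x\mapsto x$, $\partial\mapsto-\partial$ to the entries. This gives $P'Q'=1_N+(x1_N)\cdot S'$, with $P'$ a column. Hence $P'_Y$ induces an epimorphism $Y\to(\coker x_Y)^N$. By \eqref{power}, both $\ker x_Y$ and $\coker x_Y$ are $(g/N)$-small.
\end{proof}

\begin{thm}\label{koszul}
Let $M$ be a complex of $\w{W}_r$-modules with $\fdim M\leq n$. Then $\Kos(x_1,\dots,x_r;M)$ and $\Kos(\partial_1,\dots,\partial_r;M)$ have $\fdim\leq n-r$.
\end{thm}
\begin{proof}
By induction we may assume $r=1$. Let $g_l=l^{n-1}\omega_l$ with $\omega_l\to\infty$, and put $N_l=\lceil l/\sqrt{\omega_l}\rceil$. Then $N_l=o(l)$ and $gN/l^n\to\infty$, so each $h^i(M)$ is $gN$-small. By Lemma \ref{action} and Proposition \ref{count}, the kernels and cokernels of $x$ and $\partial$ on $h^i(M)$ are $g$-small. The long exact sequence for $h^*$ shows that the cones of $x$ and $\partial$ on $M$ are $g$-small.
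\end{proof}

\section{Quasi-holonomic complexes}
For a complex of sheaves $\F$ and an admissible open $U$, we abbreviate $\RG(U,\F)\in\V$ to $\F(U)$.

\subsection{Quasi-coherence}
A complex $\F$ of $\O_X$-modules is \textbf{quasi-coherent} if $\O(U)\otimes_{\O(V)}\F(V)\to\F(U)$ is an isomorphism for all affinoid opens $U\subseteq V$.

\begin{lem}\label{qc}
\leavevmode
\begin{enumerate}[(i)]
\item Quasi-coherence is local. On an affinoid $V$, the quasi-coherent complexes are those of the form $\F=\O_V\otimes_{\O(V)}M$, and then $\F(V)=M$. In particular, tensor products and pullbacks preserve quasi-coherence, and are computed on affinoids by tensor products of sections.
\item Quasi-coherent complexes are closed under colimits and countable limits.
\item Coherent $\O_X$-modules and $\C$-complexes are quasi-coherent.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) is standard \cite{BBK}, \cite{Soor1}; we recall the reasons. A rational subdomain is obtained by iterating localisations with two-term resolutions
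\begin{equation}\label{laurent}
\O(V)\langle T\rangle\xrightarrow{\ T-u\ \text{ or }\ uT-1\ }\O(V)\langle T\rangle.
\end{equation}
Together with Tate's acyclicity theorem, this gives $\O(U)\otimes_{\O(V)}\O(V')=\O(U\times_VV')$ for any morphism of affinoids $V'\to V$ and any affinoid subdomain $U\subseteq V$. Tate's resolutions are finite, so they survive tensoring with any $M$. Finally, affinoid adic spaces have finite Krull dimension, so descent for finite coverings implies hyperdescent \cite[Theorem 3.12]{CM}.

It follows that sections over affinoids commute with colimits, which gives the first half of (ii). For the second half, we must show that $\O(U)\otimes_{\O(V)}-$ commutes with countable products. By \eqref{laurent} and Tate's theorem, it suffices to show this for $c_0\otimes_K-$. In $\mathrm{Ind}(\mathrm{Ban}_K)$, products are exact and distribute over filtered colimits. A countable product of Banach spaces is the filtered colimit of their weighted $c_0$-sums, and the exact functor $c_0\otimes_K-$ commutes with these.

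For (iii), coherent modules have finite projective resolutions on smooth affinoids. On an affinoid $V$ with coordinates we have $\w{\D}_V=\O_V\otimes_KK\{\partial_1,\dots,\partial_d\}$. A coadmissible module satisfies $\M=\w{\D}_V\otimes_{\w{\D}(V)}\M(V)$ in the derived sense (\cite[Proposition 5.33]{Bode6Op}, see also \cite{Soor2}), so it is quasi-coherent. The case of $\C$-complexes follows from (ii) by truncation.
\end{proof}

\subsection{Definition and first properties}
Let $X^\circ$ be the interior over $K$ of the Berkovich space of $X$. We use the following facts from \cite[section 2.5]{Berkovich} and \cite{Temkin}.
\begin{itemize}
\item The set $X^\circ$ is open and locally compact. It is covered by the sets $V^\circ$, for $V$ an affinoid open with \'etale coordinates.
\item Every morphism $f:X\to Y$ sends $X^\circ$ to $Y^\circ$. If $f$ is partially proper, then $f^{-1}(Y^\circ)=X^\circ$.
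\item An affinoid subdomain $U\subseteq V$ lies in $V^\circ$ if and only if some closed embedding of $V$ into a unit polydisc maps $U$ into a polydisc of radius less than $1$. We then write $U\Subset V$.
\end{itemize}

Open subsets of the Berkovich space define admissible opens of $X$. For $S\subseteq X^\circ$ compact, put $\F(S^\dagger)=\varinjlim\F(T)$, where $T$ runs over the open neighbourhoods of $S$. A rational subdomain $U\Subset V$ has a neighbourhood basis of rational subdomains $\cdots\Subset U_2\Subset U_1$, obtained by relaxing the defining inequalities. So $\F(U^\dagger)=\varinjlim\F(U_i)$. If $\F$ is quasi-coherent, then
\begin{equation}\label{dagger}
\F(U^\dagger)=\O(U^\dagger)\otimes_{\O(V)}\F(V).
\end{equation}

\begin{defn}\label{defqh}
A complex of sheaves $\F$ on $X$ has $\fdim\F\leq n$ if $\fdim\F(S^\dagger)\leq n$ for every compact $S\subseteq X^\circ$.

A complex $\M\in\mathrm{D}(\w{\D}_X)$ is \textbf{quasi-holonomic} if it is quasi-coherent over $\O_X$ and $\fdim\M\leq\dim X$.
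\end{defn}

\begin{lem}\label{local}
Let $\mathfrak{V}$ be a family of affinoid opens whose interiors cover $X^\circ$. The following are equivalent:
\begin{enumerate}[(i)]
\item $\fdim\F\leq n$.
\item $\fdim\F(T)\leq n$ for every $\sigma$-compact open $T\subseteq X^\circ$.
\item $\fdim\F(U^\dagger)\leq n$ for every $V\in\mathfrak{V}$ and every rational $U\Subset V$.
\end{enumerate}
\end{lem}
\begin{proof}
If $T$ is exhausted by compact sets $S_i$, each a neighbourhood of the previous one, then $\F(T)=\mathrm{R}\varprojlim\F(S_i^\dagger)$. So (i) implies (ii) by Proposition \ref{limits}. Compact sets have bases of $\sigma$-compact open neighbourhoods, so (ii) implies (iii).

Assume (iii). The functor $S\mapsto\F(S^\dagger)$ has Mayer--Vietoris triangles for unions of compact sets, so we may suppose $S\subseteq V^\circ$ with $V\in\mathfrak{V}$. Then $S$ has a neighbourhood basis consisting of finite unions of rational subdomains $U\Subset V$. These subdomains are closed under intersection. So (i) follows by Mayer--Vietoris and passage to the colimit.
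\end{proof}

\begin{lem}\label{coherent}
A coherent $\O_X$-module $\F$ has $\fdim\F\leq\dim X$.
\end{lem}
\begin{proof}
Put $d=\dim X$. It suffices to show that $\F(V)\to\F(U)$ is $l^d$-small for $U\Subset V$. Choose a Noether normalisation $K\langle t_1,\dots,t_d\rangle\to\O(V)$. As $U\Subset V$, there are monic polynomials $q_i$ over $R$ such that $q_i(t_i)$ is topologically nilpotent on $U$ \cite[Proposition 2.5.2]{Berkovich}. Replace $t_i$ by $q_i(t_i)$.

Now $\F(V)$ has a unit ball of the form $\sum_jR\langle t\rangle v_j$, with finitely many $v_j$. Its image in $\F(U)$ is generated modulo $\pi^l$ by the $t^\alpha v_j$ with $|\alpha|\leq cl$, for a constant $c$.
\end{proof}

\subsection{Stability}
\begin{prop}\label{tensorO}
Let $V$ be an affinoid with \'etale coordinates $x_1,\dots,x_d$. Let $M$ be a complex of $\w{\D}(V)$-modules and $M'$ a complex of $\O(V)$-modules, with $\fdim M\leq n$ and $\fdim M'\leq n'$. Then
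\begin{equation*}
\fdim(M'\otimes_{\O(V)}M)\leq n+n'-d.
\end{equation*}
\end{prop}
\begin{proof}
In $\O(V)\otimes_K\w{\D}(V)$, the elements $t_i=1\otimes x_i-x_i\otimes1$ and $1\otimes\partial_i$ satisfy the relations of $W_d$. This algebra is a limit of Banach algebras, so $M'\otimes_KM$ is a complex of $\w{W}_d$-modules. By Proposition \ref{tensorK} and Theorem \ref{koszul}, the complex $\Kos(t;M'\otimes_KM)$ has $\fdim\leq n+n'-d$.

The $t_i$ form a regular sequence in $\O(V\times V)$, and the diagonal is open and closed in their vanishing locus. So $M'\otimes_{\O(V)}M$ is a direct summand of this Koszul complex.
\end{proof}

\begin{thm}\label{stability}
Let $f:X\to Y$ be a morphism, and put $d=\dim X$, $e=\dim Y$. Let $\M,\M'\in\mathrm{D}(\w{\D}_X)$ and $\N\in\mathrm{D}(\w{\D}_Y)$ be quasi-coherent, of functional dimension at most $m$, $m'$ and $n$, respectively. Then $\M'\otimes_{\O_X}\M$, $f^!\N$ and $f_+\M$ are quasi-coherent, and
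\begin{enumerate}[(i)]
\item $\fdim(\M'\otimes_{\O_X}\M)\leq m+m'-d$,
\item $\fdim f^!\N\leq n+d-e$,
\item $\fdim f_+\M\leq m+e-d$, provided that $f$ is partially proper.
\end{enumerate}
\end{thm}
\begin{proof}
As a complex of $\O_X$-modules, $f^!\N$ is a shift of $\mathbb{L}f^*\N$. So the first two complexes are quasi-coherent by Lemma \ref{qc}.

(i) Let $V$ be an affinoid open with coordinates, and let $U\Subset V$ be rational. The algebra $\O(U^\dagger)$ is idempotent over $\O(V)$, so \eqref{dagger} gives
\begin{equation*}
(\M'\otimes_{\O_X}\M)(U^\dagger)=\M'(U^\dagger)\otimes_{\O(V)}\M(U^\dagger).
\end{equation*}
Now apply Proposition \ref{tensorO} and Lemma \ref{local}.

(ii) The set $X^\circ$ is covered by the interiors of affinoids $V$ which map into some affinoid $V'\subseteq Y$ with coordinates. If $U\Subset V$ is rational, then $f(U)$ is contained in a rational subdomain $U'\Subset V'$. Hence
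\begin{equation*}
(\mathbb{L}f^*\N)(U^\dagger)=\O(U^\dagger)\otimes_{\O(V')}\N(V')=\O(U^\dagger)\otimes_{\O(V')}\N(U'^\dagger).
\end{equation*}
This has $\fdim\leq d+n-e$ by Lemma \ref{coherent} and Proposition \ref{tensorO}.

(iii) We may assume that $Y$ is an affinoid with coordinates, which we use to trivialise $\Omega_Y$. The multiplication of $\w{\D}_X$ has the Spencer resolution $\w{\D}_X\otimes_{\O_X}\wedge^\bullet\mathcal{T}_X\otimes_{\O_X}\w{\D}_X$. In coordinates, this is obtained from the split exact Koszul resolution of the diagonal of $K\{\partial_1,\dots,\partial_d\}$ by tensoring with $\O_X$. As in the algebraic case, it yields
\begin{equation*}
f_+\M\cong\mathrm{R}f_*\,\mathrm{DR}(\mathcal{P})[d],\qquad\mathcal{P}=\M\otimes_{\O_X}f^*\w{\D}_Y,
\end{equation*}
where $\mathrm{DR}(\mathcal{P})=\Omega^\bullet_X\otimes_{\O_X}\mathcal{P}$ is the de Rham complex of the $\w{\D}_X$-complex $\mathcal{P}$.

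Let $U\Subset V$ be as in (i). Then $\mathcal{P}(U^\dagger)\cong\M(U^\dagger)\otimes_KK\{y_1,\dots,y_e\}$ has $\fdim\leq m+e$. It is a complex of $\w{W}_d$-modules through the coordinates of $V$, and
\begin{equation*}
\mathrm{DR}(\mathcal{P})(U^\dagger)=\Kos(\partial_1,\dots,\partial_d;\mathcal{P}(U^\dagger)).
\end{equation*}
By Theorem \ref{koszul}, we have $\fdim\mathrm{DR}(\mathcal{P})\leq m+e-d$. If $f$ is partially proper, then the preimage of a $\sigma$-compact open subset of $Y^\circ$ is a $\sigma$-compact open subset of $X^\circ$. So Lemma \ref{local}.(ii) gives the same bound for $f_+\M$.

It remains to show that $f_+\M$ is quasi-coherent. A countable affinoid covering of $X$ writes it as a countable limit of direct images from affinoids. So by Lemma \ref{qc}.(ii), we may assume that $X$ is affinoid. The terms of $\mathrm{DR}(\mathcal{P})$ are right $f^{-1}\w{\D}_Y$-complexes of the form $\G\otimes_{f^{-1}\O_Y}f^{-1}\w{\D}_Y$, with $\G$ quasi-coherent. For an affinoid subdomain $V'\subseteq Y$, the sections of such a term over $f^{-1}V'$ are
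\begin{equation*}
\G(f^{-1}V')\otimes_{\O(V')}\w{\D}(V')=\big(\G(X)\otimes_{\O(Y)}\w{\D}(Y)\big)\otimes_{\O(Y)}\O(V').
\end{equation*}
So the direct image of each term is quasi-coherent, and hence so is $f_+\M$.
\end{proof}

\begin{cor}\label{qhstable}
The quasi-holonomic complexes form a thick subcategory of $\mathrm{D}(\w{\D}_X)$ which contains all integrable connections and is closed under colimits and countable limits. They are preserved by $\otimes_{\O_X}$, by $f^!$, by $f_+$ for $f$ partially proper, and by $\mathrm{R}\underline{\Gamma}_Z$ for $Z$ Zariski closed.
\end{cor}
\begin{proof}
Integrable connections are quasi-holonomic by Lemmas \ref{qc} and \ref{coherent}. For colimits and limits, combine Lemma \ref{qc}.(ii) with criteria (iii) and (ii) of Lemma \ref{local}, respectively. The first three operations are covered by Theorem \ref{stability}. For the last, use the triangle $\mathrm{R}\underline{\Gamma}_Z\M\to\M\to j_+j^!\M$ of \cite[Proposition 3.2]{BodeHol}, noting that $j:X\setminus Z\to X$ is partially proper.
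\end{proof}

\section{Coadmissible modules}
In this section, $K$ is discretely valued. Let $V$ be an affinoid with coordinates, and write $\w{\D}(V)=\varprojlim D_\nu$ as a Fr\'echet--Stein algebra. The dimension of a coadmissible module $M=\varprojlim M_\nu$ is $d(M)=2\dim V-j(M)$, where $j$ denotes the grade. For a sheaf $\M$, the dimension $d(\M)$ is the supremum of the $d(\M(V))$. We use three known facts.
\begin{enumerate}[(a)]
\item We have $j(M)=\min_\nu j_{D_\nu}(M_\nu)$, and $d$ does not increase under restriction to affinoid subdomains \cite[section 5]{ABW}.
\item If $i$ is a closed embedding of codimension $c$ and $\M$ is coadmissible, then $i_+\M$ is coadmissible, $i^!i_+\M\cong\M$, and $d(i_+\M)=d(\M)+c$ (\cite[section 6]{ABW}, \cite[Theorem 1.3]{Bode6Op}).
\item Let $D$ be a complete $\mathbb{Z}$-filtered ring such that $\gr D$ is commutative, Noetherian and regular of finite dimension. For a module $M$ with a good filtration, $j_D(M)$ is the codimension of the support of $\gr M$ \cite[chapter III, section 2]{LvO}.
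\end{enumerate}

\subsection{The polydisc}
Let $\BB=\Sp K\langle x_1,\dots,x_m\rangle$, and let $\BB(\rho)$ be the polydisc of radius $\rho\leq1$. All radii lie in $|\pi|^{\mathbb{Q}}$. For $|\pi|^\nu<\rho$, we equip $D(\rho,\nu)=\O(\BB(\rho))\langle\pi^\nu\partial\rangle$ with the norm
\begin{equation*}
\Big\|\sum c_{\alpha\beta}x^\alpha\partial^\beta\Big\|=\max|c_{\alpha\beta}|\,\rho^{|\alpha|}|\pi|^{-\nu|\beta|}.
\end{equation*}
This defines a complete discrete filtration with graded ring $(\gr K)[x,\xi]$, where $\gr K=k[s^{\pm1}]$. We have $\w{\D}(\BB(\rho))=\varprojlim_\nu D(\rho,\nu)$.

Let $\M$ be a non-zero coadmissible $\w{\D}_{\BB}$-module. Put $n=d(\M)$, $M=\M(\BB)$ and $M(\rho,\nu)=D(\rho,\nu)\otimes_{\w{\D}(\BB)}M$.

\begin{prop}\label{upper}
The restriction of $\M$ to the open unit polydisc has $\fdim\leq n$.
\end{prop}
\begin{proof}
We first show that $M(\rho,\nu+1)\to M(\rho',\nu)$ is $l^n$-small for $\rho'<\rho$. Give the source the quotient norm defined by finitely many generators $v_i$, and let $G$ be its graded module. By (a) and (c), the $k(s)[x,\xi]$-module $k(s)\otimes G$ has dimension at most $n$.

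Going through the elements $x^\alpha\partial^\beta v_i$ in order of increasing degree $|\alpha|+|\beta|$, select those needed to form a basis of $G$ over the graded field $\gr K$. By the theory of Hilbert polynomials, $O(t^n)$ of the selected elements have degree at most $t$. By completeness, every $v$ in the unit ball is a convergent sum of terms $c\,x^\alpha\partial^\beta v_i$, taken over the selected elements, with $\|c\,x^\alpha\partial^\beta\|\leq1$. In $M(\rho',\nu)$, such a term has norm $O(\theta^{|\alpha|+|\beta|})$, where $\theta=\max(\rho'/\rho,|\pi|)<1$. So only $O(l^n)$ terms survive modulo $\pi^l$, as claimed.

Now let $\rho'<\rho$, and choose a strictly increasing sequence $(\rho_\nu)$ between them. The restriction $\M(\BB(\rho))\to\M(\BB(\rho'))$ factors through $\varprojlim_\nu M(\rho_\nu,\nu)$, which has $\fdim\leq n$ by Proposition \ref{limits}. Hence $\fdim\M(\BB(\rho)^\dagger)\leq n$ for every $\rho<1$. Finally, for a rational $U\Subset\BB(\rho)$ we have
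\begin{equation*}
\M(U^\dagger)=\O(U^\dagger)\otimes_{\O(\BB)}\M(\BB(\rho)^\dagger).
\end{equation*}
This has $\fdim\leq m+n-m$ by Lemma \ref{coherent} and Proposition \ref{tensorO}.
\end{proof}

\begin{prop}\label{lower}
If $\fdim\M\leq n'$, then $n\leq n'$.
\end{prop}
\begin{proof}
Choose $\nu\geq1$ such that $M(1,\nu)$ has grade $2m-n$ over $D=D(1,\nu)$. Choose finitely many $v_i\in M$ generating $M(1,\nu)$, and let $L=\sum D^\circ v_i$. By (c), the reduction $\overline{L}$ is a module of dimension $n$ over $\overline{D}=k[x,\xi]$. Pick a closed point on an $n$-dimensional component of its support.

We may enlarge $K$ by a finite extension. On the underlying objects of $\V$, this only replaces sections by finite direct sums of copies of themselves, and the orthogonal families found below remain orthogonal over $K$. So suppose that the point is the reduction of some $(a,b)\in R^{2m}$. Put $y=(x-a,\pi^\nu\partial-b)$, and let $T$ be the graded module of $\overline{L}$ for the $(y)$-adic filtration. It is a graded $k[y]$-module of dimension $n$.

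For $|\pi|^{\nu/2}<\rho<1$, let $D_\rho$ be the completion of $D$ for the norm $\|\sum c_\gamma y^\gamma\|_\rho=\max|c_\gamma|\rho^{|\gamma|}$, where $y^\gamma$ denotes the ordered monomial. This is a Banach algebra with graded ring $(\gr K)[y]$. Give $M_\rho=D_\rho\otimes_DM(1,\nu)$ the quotient norm defined by the $v_i$. We claim that
\begin{equation}\label{cone}
\gr M_\rho=\gr K\otimes_kT\qquad\text{for $\rho$ close to $1$.}
\end{equation}

Let $\overline{F}_0\to\overline{L}$ be the free cover given by the $v_i$. Choose generators of its kernel whose initial forms generate the graded module of the kernel. They define a map $\overline{F}_1\to\overline{F}_0$, and we give each basis vector of $\overline{F}_1$ the order of its image. This map is strict after $(y)$-adic completion. Since completion is exact, the relations between the initial forms are generated by initial forms of relations. So we obtain a complex $\overline{F}_2\to\overline{F}_1\to\overline{F}_0$ of finite filtered free modules whose graded complex is exact in the middle, with cokernel $T$.

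As $L$ is torsion-free, this lifts to a complex $F_2\to F_1\to F_0$ of free $D^\circ$-modules with $\coker(F_1\to F_0)=L$. Take $\rho$ so close to $1$ that $\rho^j$ exceeds the absolute value of a uniformiser, for each of the finitely many orders $j$ of basis vectors. Then the image of each basis vector has as its $\|\cdot\|_\rho$-symbol the initial form of its reduction. Thus $\gr(D_\rho\otimes F_\bullet)=\gr K\otimes_k\gr\overline{F}_\bullet$ is exact in the middle. It follows that $D_\rho\otimes F_1\to D_\rho\otimes F_0$ is strict, which proves \eqref{cone}.

Choose a set $J$ of pairs $(\gamma,i)$ such that the $y^\gamma v_i$ give a $k$-basis of $T$. There is $c>0$ such that, for large $t$, at least $ct^n$ of them have $|\gamma|\leq t$. By \eqref{cone}, these elements are orthogonal in $M_\rho$, of norm $\rho^{|\gamma|}$. The elements
\begin{equation*}
\pi^{\lceil|\gamma|\log(|\gamma|+1)\rceil}y^\gamma v_i,\qquad(\gamma,i)\in J,
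\end{equation*}
tend to zero in $M$, so they define a map $\beta:c_0(J)\to M\to M_\rho$. For large $l$, those with $|\gamma|\leq l/(\log l)^2$ have norm at least $|\pi|^{l/4}$ in $M_\rho$. By orthogonality,
\begin{equation}\label{big}
w\big(\pi^{\lfloor l/2\rfloor}I_l(\beta)\big)\geq c\,l^n/(\log l)^{2n}.
\end{equation}

The polydisc $\{|x-a|\leq\rho\}$ is contained in a rational subdomain $U\Subset\BB$ defined over the original field. The homomorphism $\w{\D}(\BB)\to D_\rho$ factors through $\w{\D}(U)$, so $\beta$ factors through $\M(U^\dagger)$. Hence $\beta$ is $l^{n'+\varepsilon}$-small for every $\varepsilon>0$, and \eqref{big} gives $n\leq n'$.
\end{proof}

\subsection{The comparison theorem}
\begin{thm}\label{comparison}
A coadmissible $\w{\D}_X$-module $\M$ has $\fdim\M\leq n$ if and only if $d(\M)\leq n$.
\end{thm}
\begin{proof}
Both conditions can be checked on the affinoid opens $V$ with coordinates, so let $X=V$. Let $i:V\to\BB$ be a closed embedding, of codimension $c$.

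If $\fdim\M\leq n$, then $\fdim i_+\M\leq n+c$ by Theorem \ref{stability}. By Proposition \ref{lower} and (b), we get $d(\M)\leq n$.

Conversely, suppose $d(\M)\leq n$, and let $U\Subset V$ be rational. We can choose $i$ so that it maps $U$ into the open unit polydisc. There, $i_+\M$ has $\fdim\leq n+c$ by (b) and Proposition \ref{upper}. Applying Theorem \ref{stability}.(ii) to $\M\cong i^!i_+\M$ gives $\fdim\M(U^\dagger)\leq n$.
\end{proof}

\begin{cor}\label{bernstein}
\leavevmode
\begin{enumerate}[(i)]
\item A $\C$-complex $\M$ is quasi-holonomic if and only if all its cohomology sheaves are weakly holonomic. In that case, $\mathbb{D}\M$ is quasi-holonomic.
\item Let $\M$ be obtained from weakly holonomic modules by finitely many of the operations in Corollary \ref{qhstable} and by dualising $\C$-complexes. If $\M$ is a $\C$-complex, then its cohomology sheaves are weakly holonomic.
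\end{enumerate}
\end{cor}
\begin{proof}
Coadmissible modules are acyclic on affinoids, so $\mathrm{H}^i(\M(U^\dagger))=(\mathrm{H}^i\M)(U^\dagger)$. The first claim now follows from Lemma \ref{basic}.(ii) and Theorem \ref{comparison}.

The dual $\mathbb{D}\M$ is a $\C$-complex, and locally its base change to $D_\nu$ is the dual of the bounded complex $\M_\nu$ \cite[Theorem 9.17 and its proof]{Bode6Op}. If the cohomology of $\M$ is weakly holonomic, then up to side-changing the cohomology modules of this dual are the $\mathrm{Ext}^{\dim X}_{D_\nu}(\mathrm{H}^i\M_\nu,D_\nu)$. They have grade at least $\dim X$ by the Auslander condition \cite[Theorem A]{ABW}. By (a), this proves (i).

Part (ii) follows from (i) and Corollary \ref{qhstable}.
\end{proof}

For example, let $j:U\to X$ be a Zariski open embedding and $\mathcal{E}$ any integrable connection on $U$. If the sheaves $\mathrm{R}^ij_*\mathcal{E}$ are all coadmissible, then they are all weakly holonomic. For Gauss--Manin connections (and perfect residue field), Bode--Wiersig \cite{BW} prove coadmissibility, and leave weak holonomicity open unless $X\setminus U$ is a strict normal crossings divisor. Corollary \ref{bernstein} gives it in general.

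\section{De Rham cohomology}
Let $X$ be partially proper over $K$, and let $\M$ be a coadmissible quasi-holonomic module. The \v{C}ech--de Rham complex of $\M$ for a countable affinoid covering is a complex of Fr\'echet spaces. It has $\fdim\leq0$, by Theorem \ref{stability} applied to $X\to\Sp K$. By Lemma \ref{hausdorff}, the Hausdorff quotient of $\mathrm{H}^i_{\mathrm{dR}}(X,\M)$ is then a product of copies of $K$. For algebraic modules we can do better, by matching the sequence $N$ of section 3 with a filtration by degree.

Let now $X$ be a smooth algebraic $K$-variety of dimension $d$. For a coherent $\D_X$-module $M$, put $\M=\w{\D}_{X^{\an}}\otimes_{\D_X}M$. Choose a finite covering of $X$ by affine opens with \'etale coordinates. Their analytifications are Stein, so the associated \v{C}ech--de Rham complex of Fr\'echet spaces computes $\mathrm{H}^*_{\mathrm{dR}}(X^{\an},\M)$ and defines its topology.

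\begin{thm}\label{finiteness}
If $M$ is holonomic, then this complex is $1$-small. In particular, the maximal Hausdorff quotient of $\mathrm{H}^i_{\mathrm{dR}}(X^{\an},\M)$ is finite-dimensional for every $i$.
\end{thm}
\begin{proof}
The second claim follows from the first by Lemma \ref{hausdorff}. For the first, we may assume that $X$ is affine with coordinates $x_1,\dots,x_d$. The complex is then $\Kos(\partial_1,\dots,\partial_d;\w{M})$, where $\w{M}=\Gamma(X^{\an},\M)$ is a Fr\'echet $\w{W}_d$-module.

Choose generators $z_j$ of the algebra $\O(X)$ and generators $v_i$ of $M$. Give each $z_j$ degree $1$ and each $\partial_i$ degree $c$, where $c$ is large. This defines a filtration of $\D(X)$ by finite-dimensional subspaces, whose graded ring is commutative and finitely generated. Let $F_t\subseteq\w{M}$ be the span of the $z^\alpha\partial^\beta v_i$ of degree $|\alpha|+c|\beta|\leq t$. The Gelfand--Kirillov dimension of $M$ is the dimension of its characteristic variety \cite{MS}, so
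\begin{equation*}
\dim_KF_t=O(t^d).
\end{equation*}

The object $h^*(\w{M})$ is concentrated in degree zero. It is the colimit $Y$ of the sequences $(B/\pi^lB)_l$, where $B$ runs over the closed bounded $R$-submodules of $\w{M}$. For $N_l=o(l)$, let $Y_N\subseteq Y$ be the union of the images of the sequences
\begin{equation*}
\big((F_{sN_l}\cap B)/\pi^l\big)_l,
\end{equation*}
taken over all $B$ and all $s\geq1$. Then $Y_N$ is $N^d$-small. The operators $x_i$ and $\partial_i$ raise degrees by a bounded amount, so the $N$-action of Lemma \ref{action} restricts to $Y_N$. By Proposition \ref{count}, the complex $\Kos(\partial;Y_N)$ has $1$-small cohomology.

We claim that $Y$ is the filtered union of the $Y_N$. Granting this, the objects $h^i(\Kos(\partial;\w{M}))=\mathrm{H}^i(\Kos(\partial;Y))$ are filtered colimits of $1$-small objects, and the theorem follows.

To prove the claim, let $X_\nu=\{|z_j|\leq|\pi|^{-\nu}\text{ for all }j\}$ for $\nu\geq1$. As $c$ is large, the derivations $\pi^{c\nu}\partial_i$ preserve the unit ball of $\O(X_\nu)$ for the residue norm. Thus
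\begin{equation*}
\w{M}=\varprojlim M_\nu,\qquad M_\nu=\O(X_\nu)\langle\pi^{c\nu}\partial\rangle\otimes_{\D(X)}M.
\end{equation*}
For the quotient norm $\|\cdot\|_\nu$, each $v\in M_\nu$ is a convergent sum of terms $a\,z^\alpha\partial^\beta v_i$ with $|a|\,|\pi|^{-\nu(|\alpha|+c|\beta|)}\leq2\|v\|_\nu$.

Given $B$, put $C_\nu=2\sup_{v\in B}\|v\|_\nu$. Choose $\nu_l\to\infty$ so slowly that $C_{2\nu_l}\leq|\pi|^{-l}$ for large $l$, and set $N_l=\lceil2l/\nu_l\rceil=o(l)$. For $v\in B$, expand $v$ in $M_{2\nu_l}$ as above, and let $v^{(l)}\in F_{N_l}$ be the sum of the terms of degree at most $N_l$. For large $l$ and $\nu\leq\nu_l$,
\begin{equation*}
\|v-v^{(l)}\|_\nu\leq C_{2\nu_l}|\pi|^{\nu_lN_l}\leq|\pi|^l.
\end{equation*}
For fixed $\nu$, this covers all but finitely many $l$. For each of the remaining $l$, the left hand side is bounded uniformly in $v\in B$. So the elements $\pi^{-l}(v-v^{(l)})$ all lie in a closed bounded submodule $B'\supseteq B$. Then $B\subseteq(F_{N_l}\cap B')+\pi^lB'$ for all $l$, so the image of $(B/\pi^lB)_l$ lies in $Y_N$. This proves the claim.
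\end{proof}

\section{Further examples and questions}
We first show that the Hausdorff quotient is needed in Theorem \ref{finiteness}. The example is classical.

\begin{lem}\label{liouville}
Let $\lambda\in\mathbb{Z}_p\setminus\mathbb{Z}$ satisfy $\liminf_{j\to\infty}|\lambda+j|^{1/j}=0$. Then $\mathrm{H}^1_{\mathrm{dR}}(\mathbb{G}_m^{\an},\O x^\lambda)$ is infinite-dimensional, and its Hausdorff quotient is zero.
\end{lem}
\begin{proof}
This group is the cokernel of the operator $x^j\mapsto(\lambda+j)x^j$ on $\O(\mathbb{G}_m^{\an})$. The operator is injective with dense image, and has no continuous inverse. By the open mapping theorem, its image is not closed, and therefore has infinite codimension.
\end{proof}

The next example, taken from \cite[section 5]{BodeHol}, shows why direct images require the absence of boundary.

\begin{lem}\label{closeddisc}
Let $f$ be the embedding of the closed unit disc $S$ into a larger disc. Then $f_+\O$ is not quasi-holonomic. Its overconvergent version $\varinjlim_{r\to1^+}j_{r,+}\O$, where $j_r$ is the embedding of the open disc of radius $r$, is quasi-holonomic.
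\end{lem}
\begin{proof}
The space $(f_+\O)(S^\dagger)=K\langle x\rangle$ is an infinite-dimensional Banach space, so it is not $g$-small for any $g$. The second claim follows from Corollary \ref{qhstable}.
\end{proof}

In this way, the failures of coadmissibility found in \cite{ABW} and \cite{BB} all take place inside $\Dqh$. The direct image of $\O x^\lambda$ is quasi-holonomic for every $\lambda$, and the infinite-dimensional fibres of weakly holonomic modules have functional dimension at most zero.

Two questions remain.

\begin{ques}
Is there a subcategory of $\Dqh$, containing all integrable connections and stable under $\otimes_{\O}$, $f^!$ and partially proper $f_+$, which carries an involutive duality extending $\mathbb{D}$ on its $\C$-complexes?
\end{ques}

\begin{ques}
Does Theorem \ref{finiteness} hold for meromorphic connections on Zariski open subsets of proper rigid analytic varieties which are not algebraic?
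\end{ques}

\begin{thebibliography}{99}
\bibitem{Andre} Y. Andr\'e, \emph{Comparison theorem between algebraic and analytic De Rham cohomology (with emphasis on the $p$-adic case)}, J. Th\'eor. Nombres Bordeaux 16 (2004).
\bibitem{ABW} K. Ardakov, A. Bode, S. Wadsley, \emph{$\w{\D}$-modules on rigid analytic spaces III: weak holonomicity and operations}, Compos. Math. 157 (2021).
\bibitem{AW} K. Ardakov, S. Wadsley, \emph{$\w{\D}$-modules on rigid analytic spaces I}, J. Reine Angew. Math. 747 (2019).
\bibitem{BBK} O. Ben-Bassat, K. Kremnizer, \emph{Non-Archimedean analytic geometry as relative algebraic geometry}, Ann. Fac. Sci. Toulouse Math. 26 (2017).
\bibitem{Berkovich} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.
\bibitem{Bernstein} I. N. Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. 6 (1972).
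\bibitem{BB} T. Bitoun, A. Bode, \emph{Extending meromorphic connections to coadmissible $\w{\D}$-modules}, J. Reine Angew. Math. 778 (2021).
\bibitem{Bode6Op} A. Bode, \emph{Six operations for $\w{\D}$-modules on rigid analytic spaces}, arXiv:2110.09398.
\bibitem{BodeHol} A. Bode, \emph{Holonomic $\w{\D}$-modules on rigid analytic spaces}, arXiv:2512.08838.
\bibitem{BW} A. Bode, F. Wiersig, \emph{Gauss--Manin connections extend to holonomic coadmissible $\w{\D}$-modules}, arXiv:2609.34312.
\bibitem{CM} D. Clausen, A. Mathew, \emph{Hyperdescent and \'etale $K$-theory}, Invent. Math. 225 (2021).
\bibitem{GV} I. M. Gelfand, N. Ya. Vilenkin, \emph{Generalized functions, Vol. 4}, Academic Press, 1964.
\bibitem{Komura} Y. K\=omura, \emph{Die Nuklearit\"at der L\"osungsr\"aume der hypoelliptischen Gleichungen}, Funkcial. Ekvac. 9 (1966).
\bibitem{LvO} H. Li, F. van Oystaeyen, \emph{Zariskian filtrations}, Kluwer, 1996.
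\bibitem{MS} J. C. McConnell, J. T. Stafford, \emph{Gelfand--Kirillov dimension and associated graded modules}, J. Algebra 125 (1989).
\bibitem{PP} J. Poineau, A. Pulita, \emph{The convergence Newton polygon of a $p$-adic differential equation V: local index theorems}, arXiv:1309.3940.
\bibitem{Raskin} S. Raskin, \emph{A generalization of the $b$-function lemma}, arXiv:1611.04940.
\bibitem{Reichardt} J. Reichardt, \emph{On $\w{\D}$-modules of finite length on rigid analytic spaces}, arXiv:2604.24173.
\bibitem{vR} A. C. M. van Rooij, \emph{Non-Archimedean functional analysis}, Marcel Dekker, 1978.
\bibitem{Soor1} A. Soor, \emph{A six-functor formalism for quasi-coherent sheaves and stratifications on rigid-analytic varieties}, arXiv:2409.07592.
\bibitem{Soor2} A. Soor, \emph{$\w{\D}$-modules are quasi-coherent sheaves on an analytic stack}, arXiv:2511.07792.
\bibitem{Temkin} M. Temkin, \emph{On local properties of non-Archimedean analytic spaces II}, Israel J. Math. 140 (2004).
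\end{thebibliography}
\end{document}
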